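\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{algorithm}{Algorithm}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\Id}{\mathrm{Id}}

\title{\Large Polynomial-Time Learning of Latent Class Models with Random Class Proportions and Application to the Detection of Two-Way Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When test items leak through many sources, the detection of cheating requires fitting a model with many latent classes. In the worst case, statistical query algorithms need $J^{\Omega(\log K)}$ steps to learn a model with $K$ classes and $J$ items. We prove that this obstacle disappears once the class proportions are random, as they are in a Bayesian analysis. For \emph{every} value of the item parameters, and with high probability over the proportions alone, a latent class model can be learned in total variation with time and sample size polynomial in $J$, $K$ and the inverse accuracy. An inverse-polynomial perturbation of arbitrary proportions is enough, and no separation, rank or identifiability condition is imposed. The theorem extends to mixtures of Rasch models with a continuous ability. With a calibrated baseline, it gives a polynomial-time detection rule with nearly the power of the oracle. With no calibration and no known anchor item, it gives a polynomial-time procedure that finds both the cheaters and the leaked items at a logarithmic signal strength.
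\end{abstract}

\section{Introduction}\label{sec:intro}

Latent class models (Lazarsfeld and Henry, 1968) describe a population as a mixture of groups, within each of which the responses to a set of items are independent. Adding a continuous ability to every group gives the mixed Rasch model (Rost, 1990). Models of this kind are the standard tool for latent Differential Item Functioning (DIF), where an unknown set of items behaves differently for an unknown set of individuals (Wallin, Chen and Moustaki, 2024; Wallin and Huang, 2026).

Chen, Lu and Moustaki (2022) formulated cheating through item leakage as such a two-way outlier problem. Their model has one honest class and one class that knows all the leaked items and gains the same advantage on each. The proportion of cheaters has a beta prior, and decisions are based on the local False Discovery Rate (FDR). They pointed out that several sources of leakage and unequal advantages call for more classes and more parameters. They also noted that standard Markov chain Monte Carlo can mix slowly even with two classes, and they used parallel tempering. This leaves a basic question. Can good decisions be computed efficiently when there are many classes and nothing is known about which items each class has seen?

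In the worst case the evidence is negative. Suppose that the responses are uniformly random, except that the sum of $h$ unknown items is even. This is a mixture of $K=2^{h-1}$ equally likely classes. Statistical query algorithms, which see the data only through approximate expectations, need $J^{\Omega(\log K)}$ steps to learn it when $h\le\sqrt J$ (Blum et al., 1994; Chen and Moitra, 2019). Moreover, a polynomial-time algorithm for all latent class models would learn decision trees under the uniform distribution in polynomial time, which is a long-standing open problem (Feldman, O'Donnell and Servedio, 2008).

We show that all such difficulty depends on finely tuned class proportions. Let an adversary choose every item parameter, and then let the proportions be drawn from a prior such as the uniform distribution on the simplex. Theorem~\ref{thm:main} states that the distribution of the responses can then be learned in time polynomial in $J$, $K$ and the inverse accuracy. The exponent is an absolute constant. The classes may nearly coincide, they may far outnumber the items, and they need not be identifiable.

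Two detection results follow. When the honest population has been calibrated, individuals can be ranked almost as well as by the oracle local FDR, whatever the patterns of leakage. When nothing has been calibrated, both the cheaters and the leaked items can be found, provided that most individuals are honest and the signal of each class is at least logarithmic. All items but one may have leaked.

The proof rests on a geometric fact. For almost all proportions, the distribution of the data determines a linear space of polynomial dimension that contains every class, even when it does not determine the classes. We prove a quantitative version of this fact and combine it with an error-correction step that prevents errors from accumulating along the test. Our results concern tractability. The exponent that we obtain is very large, and we do not propose the algorithm for operational use.

Section~\ref{sec:model} introduces the model, states the main theorem and reviews related works. Section~\ref{sec:decision} derives the decision rules, Section~\ref{sec:comp} describes the algorithm, and Section~\ref{sec:remarks} discusses limitations. Proofs are in the appendix.

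\section{A Two-Way Outlier Model with Many Classes}\label{sec:model}

\subsection{The Model}

\subsubsection{Background and notation}

Each individual gives a response vector $Y=(Y_1,\dots,Y_J)$ with entries in $\cY=\{0,\dots,M-1\}$. The individual belongs to class $a\in\{1,\dots,K\}$ with probability $w_a$, and then has a factor score $\theta\in\mathbb R^d$ drawn from an unknown distribution $G_a$. We write $\omega=(a,\theta)$, where $\theta$ ranges over the support of $G_a$. Given the parameters, individuals are independent.

Distributions are identified with their probability mass functions. We write $\|\cdot\|_1$ for the sum of the absolute values of a function, $|\cdot|$ for the Euclidean norm of a vector, and $\|\cdot\|$ for the norm of an operator. A ratio with zero denominator is taken to be zero unless stated otherwise.

\subsubsection{Response distribution}

Given $\omega=(a,\theta)$, the responses have the product distribution
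\begin{equation}\label{eq:model}
P_\omega(y)=\prod_{j=1}^J p_{\omega j}(y_j),\qquad
p_{\omega j}(y_j)\propto \nu_{aj}(y_j)\exp\{\theta^\top t_j(y_j)\}.
\end{equation}
The scoring functions $t_j:\cY\to\mathbb Z^d$ are known. The item parameters $\nu_{aj}$ are unknown and arbitrary probability vectors, with zero entries allowed. The distributions of class $a$ and of the population are
\[
F_a=\int P_{(a,\theta)}\,dG_a(\theta),\qquad f=\sum_{a=1}^K w_aF_a .
\]

\begin{example}\label{ex:lc}
If every $t_j$ is zero, then $f$ is the unrestricted latent class model, that is, an arbitrary mixture of $K$ product distributions. This includes any item response model whose latent variables take $K$ values in total, whatever its dimension and response functions.
\end{example}

\begin{example}\label{ex:rasch}
For binary items and $t_j(y)=y$, the model contains the mixed Rasch model
\begin{equation}\label{eq:rasch}
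\operatorname{logit}P(Y_j=1\mid a,\theta)=\theta-\beta_j+\delta_{aj},\qquad \delta_{1j}=0 .
\end{equation}
Class 1 is honest. Every other class has seen its own set of items, and $\delta_{aj}$ is its advantage on item $j$. These sets may overlap in any way. If individuals combine several sources, then $K$ counts the combinations that occur. The item-response model of Chen, Lu and Moustaki (2022) has $K=2$ and $\delta_{2j}\in\{0,\delta\}$.
\end{example}

\subsubsection{Assumptions}

An \emph{interval} $I=[i,k]$ is a set of consecutive items, and its score is $t_I(y)=\sum_{j\in I}t_j(y_j)$. The order of the items is arbitrary. We measure the size of the problem by an integer $S\ge100$ that bounds $J$, $K$, $M$, $d$ and the number of values of each $t_I$. We make two assumptions.

\begin{itemize}
\item[(A1)] $P_{(a,\theta)}\le S\,F_a$ for every $(a,\theta)$.
\item[(A2)] $w_a=U_a/(U_1+\dots+U_K)$, where $U_1,\dots,U_K$ are independent non-negative random variables whose densities and means are at most $S$. The $\nu_{aj}$ and $G_a$ are fixed before the $U_a$ are drawn.
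\end{itemize}

Assumption (A1) holds automatically in Example~\ref{ex:lc}. In Example~\ref{ex:rasch} we have $|\partial_\theta\log P_\omega|\le J$. Hence (A1) holds if $G_a$ gives mass at least $3/S$ to $[\theta-1/J,\theta+1/J]$ for each $\theta$ in its support. For a normal distribution truncated to a fixed range, this only requires $S$ to be of order $J$.

Assumption (A2) covers every Dirichlet prior with parameters in $[1,S]$, by taking the $U_a$ to be gamma variables. In particular it covers the $\mathrm{Beta}(2,2)$ prior of Chen, Lu and Moustaki (2022). It also covers arbitrary fixed proportions to which independent uniform variables on $[0,1/S]$ are added before renormalising.

\subsection{Main Result}

An operation means an arithmetic operation, a comparison or a square root of real numbers, or the draw of a uniform random number.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Under (A1) and (A2), Algorithm~\ref{alg:main}, given only $S$ and the scoring functions, uses at most $S^C$ individuals and $S^C$ operations and returns a probability distribution $\hat f$ with
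\[
P\big(\|\hat f-f\|_1\le 1/S\big)\ge 1-1/S .
\]
The probability is over the proportions, the data and the algorithm. Evaluating $\hat f(y)$ or $\hat f(y_j\mid y_1,\dots,y_{j-1})$, and sampling from $\hat f$, each take at most $S^C$ operations.
\end{theorem}

The assumptions remain true when $S$ is increased, so any accuracy can be requested. In particular, an arbitrary mixture of $K$ product distributions with uniformly random proportions is learned to error $\eps$, with probability $1-\eps$, in time $(JKM/\eps)^{O(1)}$. By the parity example, no statistical query algorithm achieves this for all proportions.

\subsection{Incorporating Response Times}

Suppose that each item also has a log response time which, given the class, is normal and independent of everything else. Its mean and standard deviation may depend arbitrarily on the class and the item, within $[-S,S]$ and $[1/S,S]$. A speed factor with finitely many levels can be made part of the class.

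Divide $[-S^3,S^3]$ into cells of width $S^{-4}$ and add two overflow cells. The grouped times are further items with $t_j=0$, so Theorem~\ref{thm:main} applies with $S^8$ in place of $S$. Each normal density has total variation at most $S$, and so differs from its histogram by at most $2S^{-3}$ in $L^1$, tails included. Spreading $\hat f$ over the cells therefore estimates the joint density of responses and times with $L^1$ error at most $S^{-8}+2S^{-2}\le 1/S$. The same argument applies to mixtures of Gaussians with unknown diagonal covariance matrices.

\subsection{Related Works}

For arbitrary mixtures of binary product distributions, Feldman, O'Donnell and Servedio (2008) gave an algorithm with exponent $O(K^3)$. Chen and Moitra (2019) reduced the exponent to $O(K^2)$, and to $O(\log K)$ for mixtures of subcubes, apart from factors depending on $K$. Gordon et al.\ (2024) recovered the parameters in time exponential in $K$ under a separation condition. Jain and Oh (2014) obtained polynomial time under rank and incoherence conditions. Allman, Matias and Rhodes (2009) proved identifiability for generic item parameters.

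Theorem~\ref{thm:main} is a smoothed analysis in the sense of Spielman and Teng (2004). The closest result is that of Bhaskara et al.\ (2014) on multi-view mixtures and diagonal Gaussian mixtures. They perturb the mean vector of every class, which makes the classes identifiable by tensor decomposition. Such a perturbation is not appropriate for DIF, since classes agree exactly on the unaffected items. Kalai, Samorodnitsky and Teng (2009) learned decision trees after perturbing the distribution of the inputs. To our knowledge, it has not been shown before that perturbing the $K$ proportions alone is enough.

For Gaussian mixtures with a common spherical covariance, polynomial-time algorithms were developed by Liu and Li (2022), Diakonikolas and Kane (2024), and Do and Dao (2026). The first two build a small linear space by alternately enlarging and compressing it, and we follow that pattern. Their compression uses unbiased estimates of the squares of the class means. A single binary response provides no such estimate.

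Our proof borrows several other ideas. The rank argument in Section~\ref{sec:why} goes back to Flanders (1962); see also Lov\'asz (1989). The space it produces is a tangent space to tensors of fixed tensor-train rank (Holtz, Rohwedder and Schneider, 2012). Lemma~\ref{lem:avg} is a rectangular version of spectral averaging (Simon and Wolff, 1986). Tables of one part of a sequence against another are standard in spectral learning (Hsu, Kakade and Zhang, 2012), and column sampling is due to Frieze, Kannan and Vempala (2004).

\section{Statistical Decision Theory}\label{sec:decision}

We call an individual an outlier if $a\ne1$. The rules below are applied to individuals who were not used to compute $\hat f$. Everyone can be scored by splitting the sample in two and exchanging the halves.

\subsection{Detecting Outlying Individuals with a Calibrated Baseline}

Suppose that the honest distribution $F_1$ is known, for example from earlier administrations. An oracle that knows all the parameters ranks individuals by $\mathrm{lfdr}(y)=w_1F_1(y)/f(y)$. Given $\hat w\in(0,1]$, define
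\[
\widehat{\mathrm{lfdr}}(y)=\frac{\hat wF_1(y)}{\max\{\hat wF_1(y),\hat f(y)\}} .
\]

\begin{proposition}\label{prop:fdr}
Suppose that $\|\hat f-f\|_1\le\eps$ and $w_1<1$.
\begin{enumerate}
\item Let $c\ge0$, and consider a rule that flags $y$ if $\hat f(y)>cF_1(y)$ and does not flag it if $\hat f(y)<cF_1(y)$. No rule with the same false positive rate has a true positive rate that is higher by more than $\eps/(1-w_1)$.
\item For $Y\sim f$, we have $E|\widehat{\mathrm{lfdr}}(Y)-\mathrm{lfdr}(Y)|\le\eps+|\hat w-w_1|$. If $\hat w\ge w_1$, then $E\{\mathrm{lfdr}(Y)-\widehat{\mathrm{lfdr}}(Y)\}_+\le\eps$.
\end{enumerate}
\end{proposition}

With Theorem~\ref{thm:main}, the first part shows that the whole receiver operating characteristic curve of the oracle can be approached in polynomial time, with no condition on the signal strength. The second part concerns the probabilities that enter the compound decision rule of Chen, Lu and Moustaki (2022). The proportion $w_1$ is not identifiable in general, but the choice $\hat w=1$ is conservative up to $\eps$.

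\subsection{Detecting Outlying Individuals and Items without Calibration}

We now consider model \eqref{eq:rasch} with all parameters unknown. Item $j$ is \emph{leaked} if $\delta_{aj}>0$ for some $a$. For a constant $H$, we assume the following.
\begin{itemize}
\item[(B1)] All logits lie in $[-H,H]$. The support of $G_1$ is an interval that can be partitioned into subintervals of length at most $J^{-1/2}$ and mass at least $1/S$.
\item[(B2)] Each $\delta_{aj}$ is either zero or at least $1/S$, and at least one item is not leaked.
\item[(B3)] For every $a\ge2$, $\ \min_{c\in\mathbb R}\sum_j(\delta_{aj}-c)^2\ge C_H\log S$.
\end{itemize}

\begin{theorem}\label{thm:twoway}
There are constants $C_H$ and $S_H$, depending only on $H$, such that the following holds under (A1), (A2) and (B1)--(B3) when $S\ge S_H$. A procedure using $S^{O(1)}$ individuals and operations returns a classification rule and a set of items. Outside an event of probability $1/S$, whenever $w_1\ge2/3$, the rule misclassifies a new individual with probability at most $1/S$ and the set is exactly the set of leaked items.
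\end{theorem}

If a class gains $\delta$ on $J_1$ items, the left side of (B3) is $\delta^2J_1(1-J_1/J)$. The logarithmic order cannot be improved. Indeed, take $K=2$, $G_1=G_2$ and $J_1\le J/2$. Given $\theta$, the Hellinger affinity of the two classes is at least $\exp(-\delta^2J_1/32)$. So even an oracle errs with probability at least $(w_2/2)\exp(-\delta^2J_1/16)$ when $w_2\le w_1$.

\section{Computation}\label{sec:comp}

A superscript $I$ denotes the marginal distribution on the interval $I$. For functions on disjoint intervals, $\otimes$ denotes their product, which is the Kronecker product if they are vector-valued. The symbol $\oplus$ denotes the stacking of vectors.

\subsection{The Role of Random Proportions}\label{sec:why}

Consider first Example~\ref{ex:lc}, with $f$ known exactly. Cut the test after item $j$ and regard $f$ as the matrix
\[
\sum_a w_a\,P_a^{[1,j]}\otimes P_a^{[j+1,J]} .
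\]
Its column space $\mathcal L_j$ and row space $\mathcal R_j$ have dimension at most $K$. If $P_a^{[1,j]}\notin\mathcal L_j$ and $P_a^{[j+1,J]}\notin\mathcal R_j$, then changing $w_a$ increases the rank. For almost all $w$ the rank is already maximal, so at least one half of every class lies in the corresponding space.

At $j=0$ the left half does so, and at $j=J$ the right half does. Sliding the cut, we find for each class a position $j$ with $P_a\in\mathcal L_{j-1}\otimes\mathbb R^M\otimes\mathcal R_j$. All classes therefore lie in the sum of these spaces, which has dimension at most $JK^2M$ and is determined by $f$. If an item is added to the test, the new distribution lies in a known space that is only $M$ times larger, and it can be estimated by a linear method.

We need a quantitative version for the full model. Put
\[
b=S^{10},\qquad \eps_0=S^{-32},\qquad \Psi=S^{485},\qquad r^I_\omega=P^I_\omega/f^I .
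\]
Let $L$ and $R$ be adjacent non-empty intervals, in either order. We say that $\omega$ is \emph{visible on $L$ from $R$} if there is a function $\psi$ with $|\psi|\le\Psi$ such that, for $Y\sim f$,
\begin{equation}\label{eq:visible}
E\Big\{r_\omega^L(Y_L)-E\big[\psi\big(t_L(Y_L),Y_R\big)\mid Y_L\big]\Big\}^2\le\eps_0^2 .
\end{equation}

\begin{proposition}\label{prop:visible}
Under (A1) and (A2), the following hold with probability at least $1-3S^{-2}$ over the proportions.
\begin{enumerate}
\item $r^I_\omega\le b$ for all $\omega$ and $I$.
\item For all adjacent non-empty intervals $L$ and $R$, every $\omega$ is visible on $L$ from $R$ or on $R$ from $L$.
\end{enumerate}
\end{proposition}

\subsection{The Algorithm}

Proposition~\ref{prop:visible} turns a very accurate estimate of $f$ into a less accurate description of the classes. Repeating this loss $J$ times would destroy all accuracy. We therefore describe the classes on \emph{every} interval, and use products of these descriptions to raise the error to a fixed power $m$.

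For a vector-valued function $g$ on $\cY^I$, define
\[
\operatorname{mass}(g)=\sum_x|g(x)|,\qquad
\operatorname{err}(g)=\sup_\omega\min_{|c|\le1}\|P^I_\omega-c^\top g\|_1 .
\]
Let $\iota_j(y_j)\in\mathbb R^M$ be the indicator vector of $y_j$. It has mass $M$ and error zero. Set
\[
\lambda=\frac{\eps_0^2}{S\Psi^2}=S^{-1035},\qquad m=2200,\qquad \lambda_1=S^{-30m},
\]
and let $n$ be a sufficiently large fixed power of $S$. We have not tried to optimise these exponents.

\begin{algorithm}\label{alg:main}
Every function attached to an empty interval is the constant 1. Process the intervals $I=[i,k]$ in order of increasing length, as follows.
\begin{enumerate}
\item \emph{Compression.} For each split of $I$ into non-empty intervals $L$ and $R$, taken in both orders, let $\mathbb F$ be the empirical distribution on $I$ of $n$ new individuals. Put $\hat F=(T_L\otimes T_R)\mathbb F$, where $T_L$ and $T_R$ come from Step 4. With $q_L$ and $q_R$ from Step 5, let $\hat\kappa(x,y)$ be $\hat F(x,y)/\{q_L(x)q_R(y)\}$ truncated to $[0,b]$. Draw $y^1,\dots,y^n$ from $q_R$, and let
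\[
h(x)=n^{-1/2}\big(\hat\kappa(x,y^l)\,1\{t_L(x)=t\}\big)_{l,t},
\]
where $t$ ranges over the values of $t_L$. Let $\hat\Gamma$ be the average of $hh^\top$ over $n$ draws from $q_L$. Find $V$ with $V^\top V=(\hat\Gamma+2\lambda\Id)^{-1}$, and set $\ell_{L|R}=b\,q_L\,Vh$.

\item \emph{Assembly.} Set
\[
g_I=\bigoplus_{j\in I}\ \ell_{[i,j-1]\,|\,[j,k]}\otimes\iota_j\otimes\ell_{[j+1,k]\,|\,[i,j]} .
\]

\item \emph{Error correction.} Set $g_I^{(1)}=g_I$ and, for $1\le s<m$,
\[
g_I^{(s+1)}=\sqrt{2J+1}\,\Big[g_I\oplus\bigoplus_{j\in I}\big\{(g_{[i,j-1]}\otimes\iota_j)\oplus g_{[i,j]}\big\}\otimes g^{(s)}_{[j+1,k]}\Big].
\]
Put $\phi_I=g_I^{(m)}$.

\item \emph{Projection.} Estimate $\Sigma_I=\sum_x\phi_I(x)\phi_I(x)^\top/|\phi_I(x)|$ by importance sampling with $n$ draws, as described in Appendix~\ref{app:cost}. With the estimate $\hat\Sigma_I$, put $W_I=(\hat\Sigma_I+2\lambda_1\Id)^{-1}$. For a function $\mu$ on $\cY^I$, define
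\[
T_I\mu=\phi_I^\top W_I\sum_x\mu(x)\frac{\phi_I(x)}{|\phi_I(x)|}.
\]

\item \emph{Estimation.} Let $\tilde f_I$ be the positive part of $T_I\mathbb F$, where $\mathbb F$ is the empirical distribution on $I$ of $n$ new individuals. For $x\in\cY^{[i,k-1]}$ and $y\in\cY$, set
\[
q_I(x,y)=q_{[i,k-1]}(x)\,\frac{\tilde f_I(x,y)}{\sum_{y'}\tilde f_I(x,y')},
\]
where the fraction is replaced by $1/M$ if its denominator is zero.
\end{enumerate}
Return $\hat f=q_{[1,J]}$.
\end{algorithm}

The randomness of the proportions is used only through Proposition~\ref{prop:visible}, which is a statement about the true distribution. The dependence of the algorithm's intermediate results on the proportions therefore causes no difficulty.

\section{Concluding Remarks}\label{sec:remarks}

We have shown that latent class models and mixed Rasch models with random class proportions can be learned in polynomial time for all values of the item parameters. Under the usual kind of prior on the proportions, two-way outlier detection thus remains computationally tractable when there are many patterns of leakage with unequal effects.

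The result has limitations. First, the degree of the polynomial is enormous. Second, $\hat f$ is not itself a $K$-class model, so the item parameters of the outlying classes are not returned. In general they are not identifiable. Third, the proof needs every $P_\omega$ to be bounded by a polynomial multiple of $f$. This excludes untruncated normal abilities, and priors such as the Dirichlet process that produce arbitrarily small classes. Finally, a continuous factor must have known integer scores. Unknown discrimination parameters are covered only when the ability takes finitely many values and the proportions of all ability levels are random.

Two questions seem most important for future work. One is whether very small classes can be allowed. The other is whether the geometry of Section~\ref{sec:why} leads to an algorithm that works at realistic sample sizes.

\appendix

\bigskip
\noindent{\bf\LARGE Appendix}

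\section{Proof of Proposition~\ref{prop:visible}}\label{app:visible}

\begin{lemma}\label{lem:avg}
Let $A=A_0+s\,uv^\top$, where $A_0$ is a real matrix and $u,v$ are non-zero vectors. For $\sigma>0$, put
\[
\alpha(s)=\sigma^2u^\top(AA^\top+\sigma^2\Id)^{-1}u,\qquad
\alpha'(s)=\sigma^2v^\top(A^\top A+\sigma^2\Id)^{-1}v .
\]
Then $\int_{-\infty}^\infty\sqrt{\alpha(s)\alpha'(s)}\,ds=\pi\sigma$.
\end{lemma}

\begin{proof}
Define
\[
B(s)=\begin{pmatrix}\sigma\Id&A\\-A^\top&\sigma\Id\end{pmatrix},\qquad
X=\begin{pmatrix}u&0\\0&v\end{pmatrix},\qquad
\mathcal J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
so that $B(s)=B(0)+sX\mathcal JX^\top$. The diagonal blocks of $B(s)^{-1}$ are $\sigma(AA^\top+\sigma^2\Id)^{-1}$ and $\sigma(A^\top A+\sigma^2\Id)^{-1}$. Each off-diagonal block is minus the transpose of the other. Hence the $2\times2$ matrix $D(s)=X^\top B(s)^{-1}X$ has positive diagonal entries $\alpha/\sigma$ and $\alpha'/\sigma$, and its off-diagonal entries sum to zero. In particular it is invertible.

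The resolvent identity gives $D(0)-D(s)=sD(s)\mathcal JD(0)$. Therefore
\[
D(s)^{-1}=D(0)^{-1}+s\mathcal J=\begin{pmatrix}d_1&c+s\\-c-s&d_2\end{pmatrix}
\]
for constants $d_1,d_2>0$ and $c$. Inverting, $\sqrt{\alpha\alpha'}=\sigma\sqrt{d_1d_2}/\{d_1d_2+(c+s)^2\}$. This is $\pi\sigma$ times a Cauchy density.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:visible}]
Write $Z=\sum_aU_a$ and $\bar f=\sum_aF_a$. Note that $\bar f$ does not depend on the proportions. By (A2), all $U_a$ lie in $[S^{-4},S^4]$ with probability at least $1-2S^{-2}$. In that case
\begin{equation}\label{eq:weights}
Z\le S^5,\qquad w_a\ge S^{-9},\qquad S^{-9}\bar f\le f\le\bar f,\qquad P_\omega\le bf .
\end{equation}
These inequalities pass to marginals, which proves the first part.

Fix $L$, $R$, a class $a$, and scores $t,t'$ with $\gamma:=F_a(t_L=t,\,t_R=t')>0$. By \eqref{eq:model}, the conditional distribution $Q^L_{a,t}$ of $Y_L$ given $t_L=t$ under $P_{(a,\theta)}$ does not depend on $\theta$. The same holds for $R$. Consider the matrix
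\[
A(x,y)=\frac{Zf^{L\cup R}(x,y)}{\sqrt{\bar f^L(x)\bar f^R(y)}},
\]
indexed by the $x$ with $t_L(x)=t$, $\bar f^L(x)>0$ and the $y$ with $t_R(y)=t'$, $\bar f^R(y)>0$. On this block $F_a^{L\cup R}=\gamma\,Q^L_{a,t}\otimes Q^R_{a,t'}$. Thus
\[
A=A_0+\gamma U_a\,uv^\top,\qquad u=Q^L_{a,t}\big/\sqrt{\bar f^L},\qquad v=Q^R_{a,t'}\big/\sqrt{\bar f^R},
\]
where $A_0$ is independent of $U_a$. Take $\sigma=S^{-237}$. As the density of $U_a$ is at most $S$, Lemma~\ref{lem:avg} gives $E[\gamma\sqrt{\alpha\alpha'}]\le\pi\sigma S$. There are at most $S^6$ choices of $(L,R,a,t,t')$. By Markov's inequality, with probability at least $1-S^{-2}$ all of them satisfy
\begin{equation}\label{eq:block}
\gamma\min(\alpha,\alpha')\le\sigma S^{10}=S^{-227}.
\end{equation}
Assume \eqref{eq:weights} and \eqref{eq:block} from now on.

Fix $\omega=(a,\theta)$, and put $\rho_t=P_\omega(t_L=t)$ and $\rho'_{t'}=P_\omega(t_R=t')$. Call a score typical if this probability is at least $S^{-76}$. If $t$ and $t'$ are both typical, then (A1) gives $\gamma\ge\rho_t\rho'_{t'}/S\ge S^{-153}$, so $\min(\alpha,\alpha')\le S^{-74}$. There are now two cases. Either every typical $t$ has a partner $t'$ with $\alpha\le S^{-74}$, or some typical $t$ has none. In the second case every typical $t'$ has $\alpha'\le S^{-74}$ with that $t$ as partner. The conclusions are symmetric, so we treat the first case and show that $\omega$ is visible on $L$ from $R$.

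For a typical $t$ and its partner, put
\[
z=A^\top(AA^\top+\sigma^2\Id)^{-1}u,\qquad \zeta=u-Az=\sigma^2(AA^\top+\sigma^2\Id)^{-1}u .
\]
Then $|\zeta|^2\le\alpha\le S^{-74}$ and $z=\sigma^{-2}A^\top\zeta$. By (A1), $f^{L\cup R}(x,y)\le S\bar f^L(x)\bar f^R(y)$. Hence $\sum_xA(x,y)^2\le Z^2S\bar f^R(y)$, and so $|z(y)|\le\sigma^{-2}Z\{S\bar f^R(y)\}^{1/2}$.

Define $\psi(t,y)=\rho_tZz(y)/\sqrt{\bar f^R(y)}$ for $y$ in the block. Set $\psi(t,y)=0$ for all other $y$, and for atypical $t$. Then $|\psi|\le Z^2S^{1/2}\sigma^{-2}\le\Psi$. For $x$ with a typical score $t$,
\[
P^L_\omega(x)-\sum_yf^{L\cup R}(x,y)\psi(t,y)=\rho_t\sqrt{\bar f^L(x)}\,\zeta(x).
\]
The left side of \eqref{eq:visible} is the sum over $x$ of the squares of such differences divided by $f^L(x)$. A typical score contributes at most $\rho_t^2S^9S^{-74}$. An atypical score contributes at most $b\rho_t\le S^{-66}$. The total is at most $2S^{-65}\le\eps_0^2$.
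\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix proportions for which the conclusions of Proposition~\ref{prop:visible} hold. Put $\eps_1=S^{2-m}$, and note that
\begin{equation}\label{eq:small}
3b^2S^7\eps_1\le\lambda^2/(4b^2).
\end{equation}
We repeatedly use Chebyshev's inequality in the following form. An average of $n$ independent, identically distributed vectors of Euclidean norm at most $N_0$ is within $N_0(S^7/n)^{1/2}$ of its mean, except with probability $S^{-7}$. For matrices and operators we apply it with the Hilbert--Schmidt norm $\|\cdot\|_{HS}$. In every application, $N_0$ and the required accuracy are bounded by fixed powers of $S$ that do not involve $n$ or the dimension. A single $n=S^{O(1)}$ therefore serves throughout. We call these applications \emph{sampling bounds}.

\subsection{Importance Sampling and Running Time}\label{app:cost}

Every $q_I$ is a probability distribution by construction. Since $|h|\le b$ and $\|V\|\le\lambda^{-1/2}$, we always have $|\ell_{L|R}|\le b^2\lambda^{-1/2}q_L$. Also, $|\iota_j|$ is $M$ times the uniform distribution.

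If several functions are bounded in norm by multiples of distributions, then their Kronecker product is bounded by a multiple of the product distribution. Their stack is bounded by a multiple of the uniform mixture. The function $\phi_I$ is built from the $\ell$'s and $\iota$'s by $O(m)$ layers of these operations, with at most $2J+1$ terms in each stack. Hence
\[
|\phi_I|\le S^{O(1)}\,\bar q_I,
\]
where $\bar q_I$ is an explicit mixture of $S^{O(1)}$ products of uniform distributions and $q$'s of shorter intervals. The exponent does not depend on $n$. We take $\hat\Sigma_I$ to be the average of $\phi_I\phi_I^\top/(|\phi_I|\bar q_I)$ over $n$ draws from $\bar q_I$. A sampling bound gives
\begin{equation}\label{eq:Sigma}
\|\hat\Sigma_I-\Sigma_I\|\le\lambda_1 .
\end{equation}

The dimension of $g_I$ is at most $JM(nS)^2$ for every $I$. As $m$ is constant, every stored vector and matrix has polynomial size. It remains to check that the recursive definitions can be evaluated quickly.

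Given a response vector $x$, form a table with one entry for each interval $I=[i,k]$ and each $y\in\cY$. The entry holds the values of $g_I^{(s)}$, $\tilde f_I$ and $q_I$ at $(x_i,\dots,x_{k-1},y)$. The function $\hat F(\cdot,y^l)$ is the inner product of $\phi_L$ with a stored vector. So $\ell_{L|R}$ at a point is computed from $\phi_L$ and $q_L$ at the same point. Steps 2 and 3 use only restrictions of the current point to subintervals, and Step 5 changes only its last coordinate. All these points occur in the table. The table can thus be filled in order of increasing length with $S^{O(1)}$ operations. Sampling from $q_I$ proceeds one item at a time. This proves all the claims about cost.

\subsection{Accuracy}

We show by induction on the length $|I|$ that, provided the probabilistic bounds below hold,
\begin{align}
&\operatorname{mass}(g_I)\le S^{25},\qquad\operatorname{err}(g_I)\le9\eps_0,\label{eq:i1}\\
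&\sup_\omega\|T_IP^I_\omega-P_\omega^I\|_1\le5S^{-m},\label{eq:i2}\\
&\|q_I-f^I\|_1\le12|I|S^{-m}\le\eps_1 .\label{eq:i3}
\end{align}
The induction also carries \eqref{eq:boost} and \eqref{eq:norms} below. Assume all these statements for the intervals shorter than $I$. Probabilities are conditional on the earlier steps of the algorithm.

\paragraph{Step 1.}
We claim that $\operatorname{mass}(\ell_{L|R})\le2bS$, and that
\begin{equation}\label{eq:ell}
\min_{|c|\le1}\|P^L_\omega-c^\top\ell_{L|R}\|_1\le4\eps_0\quad\text{if $\omega$ is visible on $L$ from $R$.}
\end{equation}

\emph{The kernel.} Since $f^I$ is an average of the products $P^L_\omega\otimes P^R_\omega$, \eqref{eq:i2} gives $\|(T_L\otimes T_R)f^I-f^I\|_1\le11S^{-m}$. Let $\Delta$ be the difference between the empirical and true means of $\phi_L\phi_R^\top/(|\phi_L||\phi_R|)$. By Cauchy--Schwarz, \eqref{eq:boost} and \eqref{eq:norms},
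\[
\|\hat F-(T_L\otimes T_R)f^I\|_1\le S^{28m}\big\|\Sigma_L^{1/2}W_L\Delta W_R\Sigma_R^{1/2}\big\|_{HS}\le S^{58m}\|\Delta\|_{HS}.
\]
A sampling bound makes this at most $S^{-m}$, and then $\|\hat F-f^I\|_1\le\eps_1$.

Let $\kappa(x,y)=f^I(x,y)/\{f^L(x)f^R(y)\}$. This is the average of $r^L_\omega(x)r^R_\omega(y)$ over $\omega$, so $0\le\kappa\le b$. Truncation to $[0,b]$ can only reduce the distance to $\kappa$. Hence
\[
E_{q_L\otimes q_R}|\hat\kappa-\kappa|\le\|\hat F-f^I\|_1+b\,\|f^L\otimes f^R-q_L\otimes q_R\|_1\le3b\eps_1,
\]
and $E_{q_L\otimes q_R}(\hat\kappa-\kappa)^2\le3b^2\eps_1$.

\emph{The sampled columns.} We work in $L^2(q_L)$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|_2$. Let $\mathcal H$ be the operator $c\mapsto c^\top h$. Let $\mathcal H_0$ be the same operator with $\kappa$ in place of $\hat\kappa$. Both have norm at most $b$. The range of $\mathcal H_0$ lies in the span of the functions $Q^L_{a,t}/f^L$, so its rank is at most $S^2$.

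The expectation of $\|\mathcal H-\mathcal H_0\|_{HS}^2$ over $y^1,\dots,y^n$ is at most $3b^2\eps_1$. By Markov's inequality and \eqref{eq:small}, except with probability $S^{-7}$,
\begin{equation}\label{eq:HH}
\|\mathcal H-\mathcal H_0\|_{HS}\le\lambda/(2b).
\end{equation}
Give functions $\psi(t,y)$ the squared norm $\sum_tE_{q_R}\psi(t,\cdot)^2$, and define
\[
(\cK\psi)(x)=\sum_yq_R(y)\kappa(x,y)\psi(t_L(x),y).
\]
The operator $\mathcal H_0\mathcal H_0^*$ is the average of the $n$ independent operators with kernels $1\{t_L(x)=t_L(x')\}\kappa(x,y^l)\kappa(x',y^l)$. Each has Hilbert--Schmidt norm at most $b^2$ and mean $\cK\cK^*$. A sampling bound gives $\|\mathcal H_0\mathcal H_0^*-\cK\cK^*\|\le\lambda$. By \eqref{eq:HH}, also $\|\mathcal H\mathcal H^*-\mathcal H_0\mathcal H_0^*\|\le\lambda$. Thus
\begin{equation}\label{eq:order}
\mathcal H\mathcal H^*+3\lambda\Id\succeq\cK\cK^*+\lambda\Id .
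\end{equation}
Put $\Gamma=\mathcal H^*\mathcal H=E_{q_L}hh^\top$ and $W=V^\top V$. Another sampling bound gives $\|\hat\Gamma-\Gamma\|\le\lambda$, so
\[
(\Gamma+3\lambda\Id)^{-1}\preceq W\preceq(\Gamma+\lambda\Id)^{-1}.
\]

\emph{Mass.} By the Eckart--Young theorem and \eqref{eq:HH}, the eigenvalues of $\Gamma$ after the $S^2$ largest sum to at most $\lambda$. Hence
\[
E_{q_L}|Vh|^2=\operatorname{tr}(W\Gamma)\le\operatorname{tr}\{(\Gamma+\lambda\Id)^{-1}\Gamma\}\le S^2+1 .
\]
It follows that $\operatorname{mass}(\ell_{L|R})=b\,E_{q_L}|Vh|\le2bS$.

\emph{Approximation.} Let $\psi$ satisfy \eqref{eq:visible}, and write $r=r^L_\omega$. The conditional expectation in \eqref{eq:visible} is $\sum_yf^R(y)\kappa(x,y)\psi(t_L(x),y)$, which is uniformly within $b\Psi\eps_1$ of $\cK\psi$. The difference in \eqref{eq:visible} is bounded by $2\Psi$, so changing $f^L$ to $q_L$ changes its mean square by at most $4\Psi^2\eps_1$. Thus $\|r-\cK\psi\|_2^2\le2\eps_0^2$. Also $\lambda\|\psi\|^2\le\lambda S\Psi^2=\eps_0^2$.

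Put $\Pi=\mathcal HW\mathcal H^*$, so that $0\preceq\Pi\preceq\Id$. The lower bound on $W$, \eqref{eq:order} and the ridge regression identity give
\begin{align*}
\|r-\Pi r\|_2^2&\le\langle r,(\Id-\Pi)r\rangle\le3\lambda\langle r,(\mathcal H\mathcal H^*+3\lambda\Id)^{-1}r\rangle\\
&\le3\lambda\langle r,(\cK\cK^*+\lambda\Id)^{-1}r\rangle
=3\min_{\psi'}\big\{\|r-\cK\psi'\|_2^2+\lambda\|\psi'\|^2\big\}\le9\eps_0^2 .
\end{align*}
Take $c=V\mathcal H^*r/b$. Then $|c|^2=\langle r,\Pi r\rangle/b^2\le1$ and $c^\top\ell_{L|R}=q_L\,\Pi r$. Since $P^L_\omega=f^Lr$,
\[
\|P_\omega^L-c^\top\ell_{L|R}\|_1\le b\eps_1+\|r-\Pi r\|_2\le4\eps_0 .
\]
This proves \eqref{eq:ell}.

\paragraph{Step 2.}
Mass is multiplicative under $\otimes$ and subadditive under $\oplus$. Hence $\operatorname{mass}(g_I)\le JM(2bS)^2\le S^{25}$.

Fix $\omega$. Let $j$ be the first index in $[i,k-1]$ such that $\omega$ is not visible on $[i,j]$ from $[j+1,k]$, and let $j=k$ if there is none. Then $[i,j-1]$ is empty or $\omega$ is visible on it from $[j,k]$. By Proposition~\ref{prop:visible}, $[j+1,k]$ is empty or $\omega$ is visible on it from $[i,j]$. Apply \eqref{eq:ell} to the outer factors of
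\[
P^I_\omega=P_\omega^{[i,j-1]}\otimes p_{\omega j}\otimes P_\omega^{[j+1,k]},
\]
and use only the $j$th block of $g_I$. The coefficient vector has norm at most one, and the error is at most $8\eps_0+16\eps_0^2\le9\eps_0$. This proves \eqref{eq:i1}, including the case $|I|=1$.

\paragraph{Step 3.}
We claim that, for $1\le s\le m$,
\begin{equation}\label{eq:boost}
\operatorname{mass}(g_I^{(s)})\le S^{28s},\qquad\operatorname{err}(g_I^{(s)})\le S^{-30s}.
\end{equation}
The case $s=1$ follows from \eqref{eq:i1}. Each further level multiplies the bound on the mass by at most $\sqrt{2J+1}\,\{1+J(M+1)\}S^{25}\le S^{28}$.

For the error, fix $\omega$. Put $v_{i-1}=1$, and for $j\in I$ choose $v_j=c_j^\top g_{[i,j]}$ within $9\eps_0$ of $P_\omega^{[i,j]}$, with $|c_j|\le1$. Then $d_j=v_{j-1}\otimes p_{\omega j}-v_j$ satisfies $\|d_j\|_1\le18\eps_0$. Telescoping gives the exact identity
\[
P^I_\omega=v_k+\sum_{j\in I}d_j\otimes P_\omega^{[j+1,k]} .
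\]
Replace each $P_\omega^{[j+1,k]}$ by its approximation from $g^{(s)}_{[j+1,k]}$. The resulting error is at most $18\eps_0J\,S^{-30s}\le S^{-30(s+1)}$. The resulting function is a linear combination of the $2|I|+1$ blocks in the definition of $g_I^{(s+1)}$, each with a coefficient vector of norm at most one. The factor $\sqrt{2J+1}$ makes the norm of the whole coefficient vector at most one. This proves \eqref{eq:boost}.

\paragraph{Step 4.}
We omit the subscript $I$. By \eqref{eq:Sigma}, $\Sigma+\lambda_1\Id\preceq W^{-1}\preceq\Sigma+3\lambda_1\Id$. Hence $W\Sigma W\preceq W\preceq\lambda_1^{-1}\Id$. Using Cauchy--Schwarz and \eqref{eq:boost} for the second inequality, we obtain
\begin{equation}\label{eq:norms}
\|\Sigma^{1/2}W\|\le\lambda_1^{-1/2},\qquad
\|c^\top\phi\|_1\le S^{14m}|\Sigma^{1/2}c|\quad\text{for all }c .
\end{equation}
Write $P^I_\omega=c^\top\phi+z$, with $|c|\le1$ and $\|z\|_1\le\lambda_1$. Then
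\[
TP^I_\omega-P^I_\omega=\phi^\top W\Big\{(\Sigma-W^{-1})c+\sum_xz(x)\frac{\phi(x)}{|\phi(x)|}\Big\}-z .
\]
The vector in braces has norm at most $4\lambda_1$. By \eqref{eq:norms}, the $\|\cdot\|_1$ norm of the right side is at most $4S^{14m}\lambda_1^{1/2}+\lambda_1\le5S^{-m}$. This proves \eqref{eq:i2}.

\paragraph{Step 5.}
Averaging \eqref{eq:i2} over $\omega$ gives $\|T_If^I-f^I\|_1\le5S^{-m}$. By \eqref{eq:norms} and a sampling bound for $\phi_I/|\phi_I|$, we have $\|T_I\mathbb F-T_If^I\|_1\le S^{-m}$. Taking the positive part does not increase the distance to $f^I$, so $\|\tilde f_I-f^I\|_1\le6S^{-m}$.

If $u$ and $u'$ are non-negative vectors and $u'=\|u'\|_1p$ for a probability vector $p$, then $\|u-\|u\|_1p\|_1\le2\|u-u'\|_1$. Apply this to $f^I(x,\cdot)$ and $\tilde f_I(x,\cdot)$ and sum over $x$. The triangle inequality then gives
\[
\|q_I-f^I\|_1\le\|q_{[i,k-1]}-f^{[i,k-1]}\|_1+2\|\tilde f_I-f^I\|_1\le12|I|S^{-m}.
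\]
This proves \eqref{eq:i3} and completes the induction.

We used four probabilistic bounds for each ordered split and two for each interval. There are at most $S^4$ of them, and each fails with conditional probability at most $S^{-7}$. Together with Proposition~\ref{prop:visible}, the total failure probability is at most $3S^{-2}+S^{-3}\le1/S$. Otherwise $\|\hat f-f\|_1\le\eps_1\le1/S$. \qed

\section{Proofs of the Detection Results}

\begin{proof}[Proof of Proposition~\ref{prop:fdr}]
Let $\hat D(y)$ and $D(y)$ be the probabilities of flagging $y$ under the given rule and a competitor, with $\sum_y(D-\hat D)F_1=0$. The Neyman--Pearson lemma gives $\sum_y(D-\hat D)\hat f\le0$. Hence $\sum_y(D-\hat D)f\le\eps$. The left side is $1-w_1$ times the difference of the true positive rates, which proves the first part.

For $u,v,v'\ge0$, we have
\[
v\,\Big|\frac u{\max(u,v)}-\frac u{\max(u,v')}\Big|\le|v-v'| .
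\]
Thus $\widehat{\mathrm{lfdr}}$ is within $\eps$ of $\min(1,\hat wF_1/f)$ in $L^1(f)$. The latter function is within $|\hat w-w_1|$ of $\mathrm{lfdr}$ in $L^1(f)$, and it is at least $\mathrm{lfdr}$ if $\hat w\ge w_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twoway}]
Apply Theorem~\ref{thm:main} with $S^{14}$ in place of $S$. Outside an event of probability $S^{-14}+2S^{-2}$, we have $\|\hat f-f\|_1\le S^{-14}$, and \eqref{eq:weights} holds with the original $S$. Assume this, and assume $w_1\ge2/3$.

\emph{Response profiles.} Let $p_\omega\in(0,1)^J$ be the vector of success probabilities of $\omega$. Estimate it by the vector $\hat p(Y)$ with entries $\hat f(Y_j=1\mid Y_1,\dots,Y_{j-1})$. We use the affinity argument of Barron and Cover (1991) in sequential form.

Let $A_j$ be the Hellinger affinity between the Bernoulli distributions given by the $j$th entries of $p_\omega$ and $\hat p(Y)$. It depends only on $Y_1,\dots,Y_{j-1}$. Taking conditional expectations one item at a time gives
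\[
E_{P_\omega}\Big[\{\hat f(Y)/P_\omega(Y)\}^{1/2}\prod_jA_j^{-1}\Big]=1 .
\]
The squared total variation distance is at most one minus the squared affinity, so $\prod_jA_j^{-1}\ge\exp\{|\hat p(Y)-p_\omega|^2/2\}$. For a random individual, the event $\hat f(Y)<f(Y)/2$ has probability at most $2S^{-14}$. Outside it, $\hat f(Y)/P_\omega(Y)\ge1/(2b)$. With $\tau=(40\log S)^{1/2}$, Markov's inequality yields
\begin{equation}\label{eq:profile}
P\big(|\hat p(Y)-p_\omega|>\tau\big)\le2S^{-14}+\sqrt{2b}\,S^{-20}\le3S^{-14}.
\end{equation}

\emph{Individuals.} The logistic function has slope at least $c_H=e^H/(1+e^H)^2$ on $[-H,H]$. Take $C_H=1000/c_H^2$. By (B3), every outlying profile is at distance at least $5\tau>4\tau+1$ from every honest profile.

Draw $S^2$ new reference individuals. By \eqref{eq:profile}, (B1) and Hoeffding's inequality, the following hold except with probability $3S^{-12}+Se^{-2S/3}+e^{-S^2/18}$. All their estimated profiles are within $\tau$ of the true ones. Each subinterval in (B1) contains the ability of an honest reference individual. More than half of the reference individuals are honest.

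Link two individuals if their estimated profiles are within $2\tau+1$. Honest profiles from the same or adjacent subintervals are within $1/2$ of each other. So the honest reference individuals are connected, and none is linked to an outlier. They therefore form the largest component. Flag a new individual who is linked to no member of this component. The decision is correct whenever $|\hat p(Y)-p_\omega|\le\tau$, so the error probability is at most $3S^{-14}$.

\emph{Items.} We compare pairs of items, as in Bechger and Maris (2015). Let $N^a_{jl}$ be the probability of belonging to class $a$ and having $Y_j=1$ and $Y_l=0$. Put $N^+_{jl}=\sum_{a\ge2}N^a_{jl}$. Model \eqref{eq:rasch} gives $N^a_{jl}=\exp(\beta_l-\beta_j+\delta_{aj}-\delta_{al})N^a_{lj}$, and hence
\[
\Delta_{jl}:=N^+_{jl}N^1_{lj}-N^+_{lj}N^1_{jl}
=N^1_{jl}\sum_{a\ge2}\big(e^{\delta_{aj}-\delta_{al}}-1\big)N^a_{lj}.
\]
If $j$ is not leaked, then $\Delta_{jl}\le0$ for all $l$. If $j$ is leaked and $l$ is not, then by (B1), (B2) and \eqref{eq:weights},
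\[
\Delta_{jl}\ge\tfrac23(1+e^H)^{-4}S^{-10}\ge S^{-11}
\]
once $S_H$ is large enough.

Estimate $N^1_{jl}$ and $N^+_{jl}$ from $S^{31}$ new individuals, using the flags in place of the true statuses. By Chebyshev's inequality and the error bound for the flags, all estimates are within $2S^{-13}$ of their targets, except with probability $S^{-3}$. Every $\Delta_{jl}$ is then estimated to within $8S^{-13}$. Declaring $j$ leaked if $\max_{l\ne j}\hat\Delta_{jl}>S^{-11}/2$ therefore recovers the leaked items exactly. The failure probabilities sum to less than $1/S$.
\end{proof}

\section*{References}
\begingroup\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Allman, E. S., Matias, C. and Rhodes, J. A. (2009). Identifiability of parameters in latent structure models with many observed variables. \emph{Annals of Statistics}, 37.
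\item Barron, A. R. and Cover, T. M. (1991). Minimum complexity density estimation. \emph{IEEE Transactions on Information Theory}, 37.
\item Bechger, T. M. and Maris, G. (2015). A statistical test for differential item pair functioning. \emph{Psychometrika}, 80.
\item Bhaskara, A., Charikar, M., Moitra, A. and Vijayaraghavan, A. (2014). Smoothed analysis of tensor decompositions. \emph{STOC}.
\item Blum, A., Furst, M., Jackson, J., Kearns, M., Mansour, Y. and Rudich, S. (1994). Weakly learning DNF and characterizing statistical query learning using Fourier analysis. \emph{STOC}.
\item Chen, S. and Moitra, A. (2019). Beyond the low-degree algorithm: Mixtures of subcubes and their applications. \emph{STOC}. arXiv:1803.06521.
\item Chen, Y., Lu, Y. and Moustaki, I. (2022). Detection of two-way outliers in multivariate data and application to cheating detection in educational tests. \emph{Annals of Applied Statistics}, 16. arXiv:1911.09408.
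\item Diakonikolas, I. and Kane, D. M. (2024). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.
\item Do, N. T. and Dao, Q. H. (2026). Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.
\item Feldman, J., O'Donnell, R. and Servedio, R. A. (2008). Learning mixtures of product distributions over discrete domains. \emph{SIAM Journal on Computing}, 37.
\item Flanders, H. (1962). On spaces of linear transformations with bounded rank. \emph{Journal of the London Mathematical Society}, 37.
\item Frieze, A., Kannan, R. and Vempala, S. (2004). Fast Monte-Carlo algorithms for finding low-rank approximations. \emph{Journal of the ACM}, 51.
\item Gordon, S. L., Jahn, E., Mazaheri, B., Rabani, Y. and Schulman, L. J. (2024). Identification of mixtures of discrete product distributions in near-optimal sample and time complexity. \emph{COLT}. arXiv:2309.13993.
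\item Holtz, S., Rohwedder, T. and Schneider, R. (2012). On manifolds of tensors of fixed TT-rank. \emph{Numerische Mathematik}, 120.
\item Hsu, D., Kakade, S. M. and Zhang, T. (2012). A spectral algorithm for learning hidden Markov models. \emph{Journal of Computer and System Sciences}, 78.
\item Jain, P. and Oh, S. (2014). Learning mixtures of discrete product distributions using spectral decompositions. \emph{COLT}. arXiv:1311.2972.
\item Kalai, A. T., Samorodnitsky, A. and Teng, S.-H. (2009). Learning and smoothed analysis. \emph{FOCS}.
\item Lazarsfeld, P. F. and Henry, N. W. (1968). \emph{Latent Structure Analysis}. Houghton Mifflin.
\item Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. \emph{STOC}. arXiv:2112.00706.
\item Lov\'asz, L. (1989). Singular spaces of matrices and their application in combinatorics. \emph{Boletim da Sociedade Brasileira de Matem\'atica}, 20.
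\item Rost, J. (1990). Rasch models in latent classes: An integration of two approaches to item analysis. \emph{Applied Psychological Measurement}, 14.
\item Simon, B. and Wolff, T. (1986). Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Communications on Pure and Applied Mathematics}, 39.
\item Spielman, D. A. and Teng, S.-H. (2004). Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{Journal of the ACM}, 51.
\item Wallin, G., Chen, Y. and Moustaki, I. (2024). DIF analysis with unknown groups and anchor items. \emph{Psychometrika}, 89. arXiv:2305.00961.
\item Wallin, G. and Huang, Q. (2026). Differential item functioning: Methodological advances in detection, identification, and interpretation. arXiv:2611.31696.
\end{list}
\endgroup

\end{document}
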